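\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{St}[Th]{Proposition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Mx}{\mathcal{M}_\beta}
\newcommand{\eps}{\varepsilon}
\newcommand{\BV}{\mathrm{BV}^\Omega}
\DeclareMathOperator{\supp}{supp}

\title{Atomic decomposition for vectorial measures\\ with restricted spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a space of measures defined by a smooth Fourier constraint admits an atomic decomposition into Frostman measures of dimension~$\beta$ if and only if its elements are absolutely continuous with respect to the Hausdorff measure of the same dimension. As a consequence, Uchiyama's theorem on the Hardy space has an analog in every integer dimension between~$1$ and~$d$.
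\end{abstract}

\section{Introduction}\label{S1}

Fix natural numbers~$d$ and~$l$. A charge is a~$\Co^l$-valued Borel measure on~$\R^d$ with finite total variation~$\|\mu\|$. Let~$\Omega$ be a smooth map from~$S^{d-1}$ to a Grassmannian of complex subspaces of~$\Co^l$, and let~$\pi(\xi)$ be the orthogonal projection onto~$\Omega(\xi/|\xi|)$. We study the space
\[
\BV=\{\mu \mid \hat\mu(\xi)\in\Omega(\xi/|\xi|)\ \text{for all}\ \xi\ne0\},\qquad \hat\mu(\xi)=\int e^{-2\pi i\langle\xi,x\rangle}\,d\mu(x).
\]
It is invariant under translations, dilations, and convolutions with finite scalar measures. It also contains the weak-* limits of its bounded sequences.

We call~$\Omega$ rational if~$\pi=L/q$, where~$L$ is a homogeneous matrix polynomial and~$q$ is a homogeneous scalar polynomial without zeros in~$\R^d\setminus\{0\}$. This is the case when~$\Omega(\zeta)$ is the kernel or the image of the symbol~$A(\zeta)$ of a homogeneous differential operator of constant rank~$r$. Indeed, if~$s^{l-r}p_\xi(s)$ is the characteristic polynomial of~$A^*A(\xi)$, the projection onto the kernel equals~$p_\xi(A^*A(\xi))/p_\xi(0)$; for the image, pass to the adjoint. Gradients, symmetric gradients, and solenoidal charges are the standard examples.

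There are two groups of results saying that charges in~$\BV$ are better than arbitrary ones. The qualitative results, which begin with~\cite{RW}, forbid concentration on sets of small dimension. The quantitative ones are the Fefferman--Stein and Bourgain--Brezis inequalities. Stolyarov suggested in~\cite{St} that dimension estimates and Bourgain--Brezis inequalities have a common source. We will show that the qualitative property by itself implies a structure theorem from which such inequalities follow, and that no dimension is lost on the way.

\begin{Def}
Let~$\beta\in(0,d]$. A charge~$b$ is a~$\beta$-atom if it is supported in a ball of some radius~$\rho$ and
\[
b(\R^d)=0,\qquad |b|(B_r(x))\le (r/\rho)^\beta\quad\text{for all } x\in\R^d,\ r>0.
\]
\end{Def}

We write~$\Ha^\beta$ for the Hausdorff measure and~$\Ha^\beta_\infty(E)=\inf\{\sum(\operatorname{diam}E_i)^\beta\mid E\subset\bigcup E_i\}$ for the Hausdorff content. We also set
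\[
\Mx\mu=\sup_{t>0}t^{\frac{d-\beta}{2}}|e^{t\Delta}\mu|,\qquad \int f\,d\Ha^\beta_\infty=\int_0^\infty\Ha^\beta_\infty(\{f>s\})\,ds.
\]
The notation~$A\lesssim B$ stands for~$A\le CB$, where~$C$ depends only on~$d,l,\beta,\Omega$ and on fixed auxiliary functions. Here is the main result.

\begin{Th}\label{Main}
For any smooth~$\Omega$ and any~$\beta\in(0,d]$, the following statements are equivalent.
\begin{enumerate}[1\textup{)}]
\item If~$\mu\in\BV$ and~$\Ha^\beta(E)=0$, then~$|\mu|(E)=0$.
\item The inequality~$\int\Mx\mu\,d\Ha^\beta_\infty\lesssim\|\mu\|$ holds for all~$\mu\in\BV$.
\item Every~$\mu\in\BV$ is the sum of a series~$\sum\lambda_ib_i$, where the~$b_i$ are~$\beta$-atoms and~$\sum|\lambda_i|\lesssim\|\mu\|$.
\end{enumerate}
If these statements hold, $\Omega$ is rational, and~$\beta<d$, then the atoms may be chosen in~$\BV$.
\end{Th}

The first statement can be checked under the antisymmetry condition of~\cite{St}. For~$a\in\Co^l$, put~$\Omega^{-1}(a)=\{\zeta\in S^{d-1}\mid a\in\Omega(\zeta)\}$.

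\begin{Th}\label{Anti}
Let~$k\in\{1,\dots,d\}$. Suppose that for each~$a\in\Co^l\setminus\{0\}$ there is a~$k$-dimensional subspace~$V_a\subset\R^d$ with
\begin{equation}\label{AntiCond}
\Omega^{-1}(a)\cap(-\Omega^{-1}(a))\cap V_a=\varnothing.
\end{equation}
Then the three statements of Theorem~\textup{\ref{Main}} hold with~$\beta=k$.
\end{Th}

The main theorem of~\cite{St} derives from~\eqref{AntiCond} that non-zero charges in~$\BV$ have lower Hausdorff dimension at least~$k$. This is statement 1) for all~$\beta<k$. For differential constraints, statement 1) with~$\beta=k$ was proved in~\cite{ADHR}; see also~\cite{AW}.

To our knowledge, statement 3) has appeared in the literature only in special cases. For~$k=d$, it says that~$\BV$ embeds into the real Hardy space~$H^1$. This is Uchiyama's theorem~\cite{Uch}, which extends the Fefferman--Stein theorem~\cite{FS}. We do not use it, so we obtain a new proof. Hernandez and Spector~\cite{HS} decomposed solenoidal charges into~$1$-atoms, in the sense of weak-* limits, with the help of Smirnov's theorem. Gradients are treated in~\cite{SSS}; in that case the coarea formula is available. A general constraint comes with no geometric tool of this kind.

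Theorem~\ref{Anti} applies to all first order systems of constant rank, with~$k$ equal to the least dimension of a flat solution if that is positive (see~\cite{ADHR}). It applies with~$k=d-1$ to symmetric gradients, since the sets~$\Omega^{-1}(a)$ are finite for them, and, by~\cite{AR}, to the images of all complex-elliptic operators. For instance, if~$d\ge2$, then the strain of a function of bounded deformation is an absolutely convergent sum of compactly supported strains obeying the~$(d-1)$-dimensional Frostman condition.

Spector and Stolyarov~\cite{SS} introduced a scale of atomic spaces~$DS_\beta$ that joins the space of measures to~$H^1$. Our atoms are, coordinatewise, bounded multiples of theirs, so statement 3) gives~$\BV\subset DS_\beta$. By Theorems 1 and 2 of~\cite{SS}, the Riesz potential~$I_\alpha$ then maps~$\BV$ to the Besov--Lorentz space~$\dot B^{0,1}_{d/(d-\alpha),1}$ for~$0<\alpha<d$. It also maps~$\BV$ to~$L^1(\omega)$ if~$d-\beta<\alpha<d$ and~$\omega(B_r(x))\le r^{d-\alpha}$ for all balls. Condition~\eqref{AntiCond} with~$k=1$ is the cancellation condition~$\bigcap_\zeta\Omega(\zeta)=\{0\}$. Thus the limiting Sobolev inequalities of~\cite{BB,VS,StHLS} for~$\BV$ and Uchiyama's theorem come from the two extreme cases of one statement.

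The proof of Theorem~\ref{Main} has two steps, and a Carleson type inequality connects them. Let~$Q$ be a half-open dyadic cube with center~$c_Q$ and side~$\ell(Q)=2^{-j(Q)}$; we call~$j(Q)$ its generation. Given a charge~$\mu$, put~$u_j=e^{4^{-j}\Delta}\mu$ and
\[
w_Q(x)=\Big(1+\frac{|x-c_Q|}{\ell(Q)}\Big)^{-2d-1},\qquad N(Q)=\sum_{j\ge j(Q)}2^{\frac{j(Q)-j}{2}}\int w_Q|u_j|.
\]
For a family~$\F$ of dyadic cubes, let~$\Sigma(\F)=\sum_{Q\in\F}\ell(Q)^\beta$ and~$\F|_D=\{Q\in\F\mid Q\subset D\}$. We say that~$\F$ is~$\Lambda$-sparse if~$\Sigma(\F|_D)\le\Lambda\ell(D)^\beta$ for every dyadic cube~$D$. Finally, let
\[
\|\mu\|_\beta=\|\mu\|+\sup\Big\{\sum_{Q\in\F}N(Q)\ \Big|\ \F\text{ is $2$-sparse}\Big\}.
\]
The first step is the principal one.

\begin{Th}\label{Carleson}
If statement \textup{1)} of Theorem~\textup{\ref{Main}} holds, then~$\|\mu\|_\beta\lesssim\|\mu\|$ for all~$\mu\in\BV$.
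\end{Th}

The second step concerns arbitrary charges.

\begin{Th}\label{Atoms}
Any charge~$\mu$ satisfies~$\int\Mx\mu\,d\Ha^\beta_\infty\lesssim\|\mu\|_\beta$. If~$\beta<d$, then also
\begin{enumerate}[a\textup{)}]
\item $\|\mu\|_\beta\lesssim\|\mu\|+\int\Mx\mu\,d\Ha^\beta_\infty$;
\item if~$\|\mu\|_\beta<\infty$, then~$\mu=\sum\lambda_ib_i$ with~$\beta$-atoms~$b_i$ and~$\sum|\lambda_i|\lesssim\|\mu\|_\beta$. When~$\Omega$ is rational and~$\mu\in\BV$, one may take~$b_i\in\BV$.
\end{enumerate}
\end{Th}

\begin{proof}[Derivation of Theorem~\ref{Main} from Theorems~\ref{Carleson} and~\ref{Atoms}]
Theorem~\ref{Carleson} and the first assertion of Theorem~\ref{Atoms} show that 1) implies 2). If~$\beta<d$, then a) and b) show that 2) implies 3), together with the addition about rational~$\Omega$. If~$\beta=d$, then~$\Ha^d_\infty$ is comparable to the Lebesgue measure, and 2) says that~$\BV$ embeds into~$H^1$. In this case 3) is the classical atomic decomposition of~$H^1$, see~\cite[Chapter III]{Stein}. Finally, 3) implies 1), because the series converges in norm and the variation of a~$\beta$-atom vanishes on~$\Ha^\beta$-null sets.
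\end{proof}

\begin{Rem}
Theorem~\textup{\ref{Main}} does not compute the least dimension of charges in~$\BV$ for a general~$\Omega$. It identifies this number, when positive, with the supremum of those~$\beta$ for which~\textup{2)} holds, and it makes any absolute continuity theorem for~$\BV$ quantitative.
\end{Rem}

\begin{Rem}
It is proved in~\textup{\cite{SS}} that~$\int\Mx\mu\,d\Ha^\beta_\infty\lesssim\|\mu\|_{DS_\beta}$. Theorem~\textup{\ref{Atoms}} gives the converse up to the term~$\|\mu\|$, and hence a maximal function description of~$DS_\beta$.
\end{Rem}

Several ingredients are borrowed. The use of the growth of~$\|u_j\|_1$ to pay for the places where~$\mu$ is far from a vector times a positive measure comes from~\cite{ASW,StHLS} and has its roots in~\cite{Jan}. The combination of a projection, the weak type inequality, and positivity in the proof of Theorem~\ref{Anti} follows~\cite{DR,ADHR}, and the blow-up radii are chosen as in~\cite{St}. Our partitions of unity are of the type used in~\cite{HP}. The decomposition along level sets in Section~\ref{S5} is modeled on the classical one for~$H^1$.

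Section~\ref{S2} collects the estimates for the heat extension. Theorems~\ref{Anti},~\ref{Carleson}, and~\ref{Atoms} are proved in Sections~\ref{S3},~\ref{S4}, and~\ref{S5}, respectively.

\section{Heat extension considerations}\label{S2}

We denote by~$[\sigma]$ the distance from a charge~$\sigma$ to~$\BV$ in the total variation norm. This seminorm is invariant under translations and mass preserving dilations. It does not increase under convolution with a probability measure.

The cubes~$3Q$ and~$5Q$ are the concentric dilates of~$Q$. If~$\ell(Q')\le\ell(Q)$ and~$3Q'$ meets~$3Q$, then~$Q'\subset5Q$. Let~$\chi_Q$ be the translates and dilates of one smooth function such that~$0\le\chi_Q\le1$, $\chi_Q=1$ near the closure of~$Q$, and~$\supp\chi_Q$ lies in the interior of~$3Q$.

For a kernel~$K$, write~$K_j=2^{jd}K(2^j\,\cdot)$. Fix a Schwartz function~$\psi$ with~$\hat\psi=1$ on~$B_1(0)$ and~$\hat\psi=0$ outside~$B_2(0)$. Put~$S_j\mu=\psi_j*\mu$ and~$D_j=S_{j+1}-S_j$. Dividing by the Gaussian on the Fourier side, we see that
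\begin{equation}\label{Factor}
\hat K\in C_c^\infty\quad\Longrightarrow\quad K_j*\mu=\tilde K_j*u_j,
\end{equation}
where~$\tilde K$ is a Schwartz function independent of~$j$ and~$\mu$.

Call a positive function~$w$ $j$-moderate if~$w(x)\le(1+2^j|x-y|)^{2d+1}w(y)$ for all~$x,y$. The weight~$w_Q$ is~$j$-moderate for~$j\ge j(Q)$, and positive combinations of~$j$-moderate functions are~$j$-moderate. If~$w$ is~$j$-moderate, $K$ is a Schwartz function, and~$|\nabla\varphi|\le2^jw$, then
\begin{equation}\label{Moderate}
\int|K_j(x-y)|\,w(x)\,dx\lesssim w(y),\qquad \int|K_j(x-y)|\,|\varphi(x)-\varphi(y)|\,dx\lesssim w(y).
\end{equation}
The constants are bounded by a Schwartz seminorm of~$K$. The second bound follows from~$|\varphi(x)-\varphi(y)|\le(1+2^j|x-y|)^{2d+2}w(y)$. For the same reasons,
\begin{equation}\label{HeatWeight}
w_Q\lesssim e^{t\Delta}w_Q\lesssim w_Q,\qquad 0\le t\le\ell(Q)^2.
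\end{equation}

The first lemma says that the high frequency part of a charge may be cut off in space at a small cost. In this section, the constants do not depend on the integer~$M$.

\begin{Le}\label{Local}
Let~$\mu\in\BV$ and~$M\ge0$. Let~$\varphi$ be a smooth function supported in~$3Q$ with~$\ell(Q)\|\nabla\varphi\|_\infty\le1$. Then
\begin{align}
[\varphi(\mu-u_{j(Q)+M})]&\lesssim2^{-M/2}N(Q),\label{Loc1}\\
\ell(Q)\|\nabla(\varphi u_{j(Q)+M})\|_1&\lesssim2^{3M/2}N(Q).\label{Loc2}
\end{align}
\end{Le}
\begin{proof}
By scaling, we may assume~$j(Q)=0$. Then~$|\varphi|+|\nabla\varphi|\lesssim w_Q$ and~$\int w_Q|u_j|\le2^{j/2}N(Q)$ for~$j\ge0$. Both~$u_M$ and~$2^{-M}\nabla u_M$ have the form~$K_M*u_{M+1}$ with a fixed Schwartz kernel, so~\eqref{Loc2} follows from~\eqref{Moderate}.

Let~$h=S_0(\mu-u_M)$ and~$h_j=D_j(\mu-u_M)$ for~$j\ge0$. On the annulus~$1\le|\xi|\le4$, the function~$1-e^{-4\pi^24^{j-M}|\xi|^2}$ and each of its derivatives are~$O(\min(1,4^{j-M}))$. For~$j=0$, the same is true on the ball~$|\xi|\le2$. Therefore, arguing as in~\eqref{Factor} and using~\eqref{Moderate}, we get
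\[
\|\varphi h\|_1\lesssim4^{-M}N(Q),\qquad \int w_Q|h_j|\lesssim\min(1,4^{j-M})\,2^{j/2}N(Q).
\]
Let~$\hat K$ be the product of~$\pi(\xi)$ and a function in~$C_c^\infty(\R^d\setminus\{0\})$ that equals one for~$1\le|\xi|\le4$. Since~$\Omega$ is smooth,~$K$ is a Schwartz kernel. We have~$K_j*h_j=h_j$ and~$K_j*(\varphi h_j)\in\BV$. By the second inequality in~\eqref{Moderate}, the function
\[
e_j=\varphi h_j-K_j*(\varphi h_j)=\varphi\,(K_j*h_j)-K_j*(\varphi h_j)
\]
satisfies~$\|e_j\|_1\lesssim2^{-j}\int w_Q|h_j|$. Hence the series~$e=\varphi h+\sum_{j\ge0}e_j$ converges in~$L^1$, and~$\|e\|_1\lesssim2^{-M/2}N(Q)$. The charges~$\varphi S_J(\mu-u_M)-\varphi h-\sum_{0\le j<J}e_j$ form a bounded sequence in~$\BV$. Their weak-* limit~$\varphi(\mu-u_M)-e$ belongs to~$\BV$, which proves~\eqref{Loc1}.
\end{proof}

In the rest of this section,~$\mu$ is an arbitrary charge. Consider the increments
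\[
G_j=e^{(4^{-j}-4^{-j-1})\Delta}|u_{j+1}|-|u_j|\ge0,\qquad \tau(Q)=\int_QG_{j(Q)}.
\]
Since~$\int G_j=\|u_{j+1}\|_1-\|u_j\|_1$, we have
\begin{equation}\label{Telescope}
\sum_Q\tau(Q)=\sum_{j\in\Z}\int G_j\le\|\mu\|.
\end{equation}
For~$z\in\Z^d$, let~$\F^z=\{Q+\ell(Q)z\mid Q\in\F\}$. If~$\F$ is~$\Lambda$-sparse, then~$\F^z$ is~$\Lambda(2|z|+1)^d$-sparse. Indeed, the cubes that are shifted into~$D$ lie in the union of at most~$(2|z|+1)^d$ dyadic cubes of the same size as~$D$.

\begin{Le}\label{Increments}
For any family~$\F$ and any~$M\ge0$,
\begin{equation}\label{Tails}
\sum_{Q\in\F}N(Q)\lesssim\|\mu\|+\sum_{z\in\Z^d}(1+|z|)^{-2d-1}\sum_{Q\in\F^z}\int_Q|u_{j(Q)+M}|.
\end{equation}
For any~$M\ge1$, the sum over all dyadic cubes satisfies
\begin{equation}\label{Defect}
\sum_Q\Big(\int\chi_Q|u_{j(Q)+M}|-\Big|\int\chi_Qu_{j(Q)+M}\Big|\Big)\lesssim M\|\mu\|.
\end{equation}
\end{Le}
\begin{proof}
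Let~$j\ge i=j(Q)$. Integrate the identity
\[
e^{(4^{-i}-4^{-j})\Delta}|u_j|=|u_i|+\sum_{h=i}^{j-1}e^{(4^{-i}-4^{-h})\Delta}G_h
\]
against~$w_Q$. By~\eqref{HeatWeight},~$\int w_Q|u_j|$ is comparable to~$\int w_Q|u_i|+\sum_{h=i}^{j-1}\int w_QG_h$. In particular,~$\int w_Q|u_i|\lesssim\int w_Q|u_{i+M}|$, and so
\[
N(Q)\lesssim\int w_Q|u_{i+M}|+\sum_{h\ge i}2^{\frac{i-h}{2}}\int w_QG_h.
\]
The first term produces the last sum in~\eqref{Tails}. The sum of the second terms over all dyadic cubes is~$O(\|\mu\|)$ by~\eqref{Telescope}, because~$\sum_{j(Q)=i}w_Q\lesssim1$.

To prove~\eqref{Defect}, fix~$i$ and consider~$\Phi(w)=\int w|u_{i+M}|-|\int wu_{i+M}|$ for~$w\ge0$. This functional is non-negative, positively homogeneous, and superadditive, so it is monotone. Let~$j(Q)=i$ and~$x\in Q$. The heat kernel at time~$t=4^{-i}-4^{-i-M}$ centered at~$x$ is bounded below by~$c\,2^{id}\chi_Q$. Thus,
\[
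2^{id}\Phi(\chi_Q)\lesssim e^{t\Delta}|u_{i+M}|(x)-|u_i(x)|.
\]
Integration gives~$\sum_{j(Q)=i}\Phi(\chi_Q)\lesssim\|u_{i+M}\|_1-\|u_i\|_1$. It remains to sum over~$i$.
\end{proof}

\section{Blow-up considerations}\label{S3}

\begin{proof}[Proof of Theorem~\ref{Anti}]
By Theorem~\ref{Main}, it suffices to verify statement 1). Suppose that~$\mu\in\BV$, $\Ha^k(E)=0$, and~$|\mu|(E)>0$. We may take~$E$ compact. By the Besicovitch differentiation theorem (see~\cite[Chapter 2]{Mat}), there are a point~$x$ and a unit vector~$a\in\Co^l$ such that, as~$r\to0$,
\begin{equation}\label{Bes}
\int_{B_r(x)}\Big|\frac{d\mu}{d|\mu|}-a\mathbf 1_E\Big|\,d|\mu|=o\big(|\mu|(B_r(x))\big),\qquad r^{-d-1}|\mu|(B_r(x))\to\infty.
\end{equation}
Choose~$r_n\ge1/n$ at which~$r^{-d-1}|\mu|(B_r(x))$ is at least half of its supremum over~$r\ge1/n$. Then~$r_n\to0$. Let~$\mu_n\in\BV$ be the image of~$\mu/|\mu|(B_{r_n}(x))$ under the map~$y\mapsto(y-x)/(4r_n)$, and let~$E_n$ be the image of~$E$. We have
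\[
|\mu_n|(B_{1/4}(0))=1,\qquad|\mu_n|(B_R(0))\le2(4R)^{d+1}\quad\text{for } R\ge1/4.
\]
Hence, for~$Q=[0,1)^d$, the quantity~$N(Q)$ computed for~$\mu_n$ satisfies~$N(Q)\lesssim\int w_Q\,d|\mu_n|\lesssim1$.

Fix a smooth function~$\varphi$ with~$\mathbf 1_{B_{1/4}(0)}\le\varphi\le\mathbf 1_{B_{1/2}(0)}$, and let~$M\ge1$. By~\eqref{Bes}, for large~$n$ the measure~$\nu=\varphi\mathbf 1_{E_n}|\mu_n|$ satisfies~$\|\varphi\mu_n-a\nu\|\le2^{-M}$. In particular,~$1/2\le\|\nu\|\lesssim1$. Lemma~\ref{Local} provides a function~$F$ with~$[a\nu-F]\lesssim2^{-M/2}$ and~$\|\nabla F\|_1\lesssim2^{3M/2}$. Let~$g$ be the uniform probability density on the ball~$B_{4^{-M}}(0)$. Then~$\|F-g*F\|_1\lesssim2^{-M/2}$, and therefore
\begin{equation}\label{AlmostIn}
a(\nu-g*\nu)-e\in\BV\quad\text{for some charge } e\text{ with }\|e\|\lesssim2^{-M/2}.
\end{equation}

Let~$\rho$, $\rho'$, and~$e'$ be the images of~$\nu$, $g*\nu$, and~$e$ under the orthogonal projection onto~$V_a$. Their Fourier transforms are the restrictions of the original ones to~$V_a$. The measure~$\rho$ is singular, since~$\Ha^k(E_n)=0$. The measure~$\rho'$ is supported in the unit ball, has mass at least~$1/2$, and has density at most~$C4^{Md}$.

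Let~$P=\mathrm{Id}-\pi$. By~\eqref{AntiCond}, the row vector
\[
m(\xi)=\frac{a^*P(\xi)}{|P(\xi)a|^2+|P(-\xi)a|^2}
\]
is a smooth function on~$V_a\setminus\{0\}$, homogeneous of degree zero. The number~$m(\xi)a$ is real, and~$m(\xi)a+m(-\xi)a=1$. By~\eqref{AlmostIn},
\[
(\hat\rho(\xi)-\hat\rho'(\xi))\,m(\xi)a=m(\xi)\hat e'(\xi).
\]
Add to this identity its complex conjugate taken at~$-\xi$. Since~$\rho-\rho'$ is real, we obtain~$\rho-\rho'=2\operatorname{Re}T_me'$, where~$T_m$ is the Fourier multiplier on~$V_a$ with symbol~$m$.

Convolve the last identity with a smooth compactly supported approximate identity on~$V_a$. The left hand side then converges to~$-\rho'$ almost everywhere. The operator~$T_m$ is of weak type~$(1,1)$ by Mikhlin's theorem. Therefore,~$|\{\rho'>s\}|\lesssim2^{-M/2}/s$ for all~$s>0$, and
\[
\frac12\le\int\rho'\lesssim2^{-M}+\int_{2^{-M}}^{C4^{Md}}2^{-M/2}\,\frac{ds}{s}\lesssim M2^{-M/2}.
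\]
This is false for large~$M$.
\end{proof}

\section{Considerations with Riesz product flavor}\label{S4}

Throughout this section we assume statement 1) of Theorem~\ref{Main}. Then every~$\mu\in\BV$ has zero mean, because its dilates converge weakly-* to~$\mu(\R^d)\delta_0$. Consequently,
\begin{equation}\label{Mean}
|\sigma(\R^d)|\le[\sigma]\quad\text{for any charge }\sigma.
\end{equation}
We begin with a uniform version of statement 1). It concerns charges that have almost constant direction and are close to~$\BV$ modulo a smooth function.

\begin{St}\label{Stability}
There is a constant~$C_0\ge1$ with the following property. For any~$\eps>0$, there exists~$\delta\in(0,1)$ such that
\[
|\sigma|(E)\le\frac12\|\sigma\|+C_0\Big(\|\sigma\|-|\sigma(\R^d)|+[\sigma-F]\Big)+\eps\,\ell(Q)\|\nabla F\|_1
\]
whenever a charge~$\sigma$ and a smooth~$\Co^l$-valued function~$F$ are supported in~$3Q$, and~$E$ is a Borel set with~$\Ha^\beta_\infty(E)\le\delta\ell(Q)^\beta$.
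\end{St}

It is important that~$C_0$ does not depend on~$\eps$.

\begin{proof}[Proof of Theorem~\ref{Carleson} assuming Proposition~\ref{Stability}]
Let~$M\ge1$ be an integer to be chosen later; the implicit constants will not depend on it. Let~$\delta$ correspond to~$\eps=4^{-M}$.

\emph{Step 1: very sparse families.} Let~$Q_1,\dots,Q_n$ be distinct dyadic cubes with sides~$\ell_1\ge\dots\ge\ell_n$. Let~$E_i$ be the union of those~$3Q_p$, $p>i$, that meet~$3Q_i$. Assume that
\begin{equation}\label{VerySparse}
\Ha^\beta_\infty(E_i)\le\delta\ell_i^\beta\quad\text{for all }i.
\end{equation}
Write~$\chi_i=\chi_{Q_i}$, $f_i=u_{j(Q_i)+M}$, and~$F_i=\chi_if_i$. We claim that
\begin{equation}\label{Core}
T:=\sum_i\|F_i\|_1\lesssim M\|\mu\|+2^{-M/2}\sum_iN(Q_i).
\end{equation}

We smooth~$\mu$ on the cubes one after another, starting from the smallest, and do the same with its variation. Namely, put~$\mu_n=\mu$, $\nu_n=|\mu|$, and
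\[
\mu_{i-1}=F_i+(1-\chi_i)\mu_i,\qquad\nu_{i-1}=|F_i|+(1-\chi_i)\nu_i,\qquad i=n,\dots,1.
\]
Then~$|\mu_i|\le\nu_i$. Let~$\sigma_i=\chi_i\mu_i$ and~$m_i=\int\chi_i\,d\nu_i\ge\|\sigma_i\|$. Since~$\|\nu_i\|-\|\nu_{i-1}\|=m_i-\|F_i\|_1$,
\begin{equation}\label{SumM}
\sum_im_i=T+\|\mu\|-\|\nu_0\|.
\end{equation}
For~$0\le i<p$, let~$\omega_{ip}=\prod_{i<h<p}(1-\chi_h)$. By induction,
\[
\mu-\mu_i=\sum_{p>i}\omega_{ip}\chi_p(\mu-f_p),\qquad\nu_i\ge\sum_{p>i}\omega_{ip}|F_p|,\qquad\omega_{0p}+\sum_{1\le i<p}\chi_i\omega_{ip}=1.
\]
The last two relations imply
\begin{equation}\label{Count}
T\le\|\nu_0\|+\sum_i\int_{E_i}\chi_i\,d\nu_i.
\end{equation}
The first one gives
\[
\sigma_i-F_i=\chi_i(\mu-f_i)-\sum_{p>i}\chi_i\omega_{ip}\chi_p(\mu-f_p).
\]
By~\eqref{Loc1}, this yields
\begin{equation}\label{Errors}
\sum_i[\sigma_i-F_i]\lesssim2^{-M/2}\sum_iN(Q_i),
\end{equation}
provided that
\begin{equation}\label{Partition}
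\sum_{i<p}\ell_p\|\nabla(\chi_i\omega_{ip}\chi_p)\|_\infty\lesssim1\quad\text{for every }p.
\end{equation}

Let us check~\eqref{Partition}. For~$h<p$, put~$\gamma_h=C\ell_p/\ell_h$ if~$3Q_h$ meets~$3Q_p$, and~$\gamma_h=0$ otherwise. With a suitable~$C$, this number bounds both~$\ell_p|\nabla\chi_h|$ and the oscillation of~$\chi_h$ on~$3Q_p$. Each generation contributes at most~$5^d$ non-zero terms, so~$\sum\gamma_h\lesssim1$. Let~$x_h=\inf_{3Q_p}\chi_h$. For any set~$H\subset\{1,\dots,p-1\}$,
\[
\sum_{i\in H}\sup_{3Q_p}\Big(\chi_i\prod_{h\in H,\,h>i}(1-\chi_h)\Big)\le\sum_{i\in H}(x_i+\gamma_i)\prod_{h\in H,\,h>i}(1-x_h)\le1+\sum_i\gamma_i\lesssim1.
\]
Now apply the Leibniz rule in~\eqref{Partition}. The terms where~$\chi_p$ is differentiated are handled by the last inequality with~$H=\{1,\dots,p-1\}$. The terms where~$\chi_i$ is differentiated contribute at most~$\sum\gamma_i$. For a fixed~$h$, the terms where~$1-\chi_h$ is differentiated contribute~$O(\gamma_h)$, by the same inequality with~$h$ removed from~$H$. This proves~\eqref{Partition}.

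We apply Proposition~\ref{Stability} to~$\sigma_i$, $F_i$, and~$E_i$. Using~$C_0\ge1$ and~\eqref{Mean}, we get
\begin{align*}
\int_{E_i}\chi_i\,d\nu_i&\le|\sigma_i|(E_i)+m_i-\|\sigma_i\|\\
&\le\frac{m_i}{2}+C_0\Big(m_i-\Big|\int F_i\Big|+2[\sigma_i-F_i]\Big)+4^{-M}\ell_i\|\nabla F_i\|_1.
\end{align*}
By~\eqref{SumM} and~\eqref{Defect},
\[
\sum_i\Big(m_i-\Big|\int F_i\Big|\Big)\le CM\|\mu\|-\|\nu_0\|.
\]
We substitute these bounds into~\eqref{Count} and use~\eqref{SumM},~\eqref{Errors}, and~\eqref{Loc2}:
\[
T\le(1-C_0)\|\nu_0\|+\frac{T+\|\mu\|}{2}+CM\|\mu\|+C2^{-M/2}\sum_iN(Q_i).
\]
The first term is non-positive and~$T$ is finite, so~\eqref{Core} follows.

\emph{Step 2: coloring.} Let~$\F$ be a finite~$\Lambda$-sparse family,~$\Lambda\ge1$. Order it by non-increasing size. We color the cubes, from the last to the first, with~$\lceil5^d(3\sqrt d)^\beta\Lambda/\delta\rceil$ colors. When we reach~$Q$, the previously colored cubes inside~$5Q$ have total~$\Sigma$ at most~$5^d\Lambda\ell(Q)^\beta$. We give~$Q$ the color whose share in this total is the smallest. Each color class then satisfies~\eqref{VerySparse}. Summing~\eqref{Core} over the classes, we obtain
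\begin{equation}\label{Colored}
\sum_{Q\in\F}\int_Q|u_{j(Q)+M}|\lesssim\frac{\Lambda M}{\delta}\|\mu\|+2^{-M/2}\sum_{Q\in\F}N(Q).
\end{equation}
Note that the number of colors does not enter the last term.

\emph{Step 3: absorption.} Fix~$J$. Let~$A$ be the supremum of~$\Lambda^{-1}\sum_{Q\in\F}\int_Q|u_{j(Q)+M}|$ over all~$\Lambda\ge1$ and all finite~$\Lambda$-sparse families of cubes with~$|j(Q)|\le J$. It is finite, since~$A\le(2J+1)\|\mu\|$. For such a family,~\eqref{Tails} and the sparseness of~$\F^z$ give
\begin{equation}\label{Back}
\sum_{Q\in\F}N(Q)\lesssim\|\mu\|+\Lambda A.
\end{equation}
Together with~\eqref{Colored}, this implies~$A\le CM\delta^{-1}\|\mu\|+C2^{-M/2}A$. We now fix~$M$ so that~$C2^{-M/2}\le1/2$. Then~$A\lesssim\|\mu\|$ uniformly in~$J$, and~\eqref{Back} with~$\Lambda=2$ finishes the proof.
\end{proof}

To prove the proposition, we insert almost extremal charges into one another on rapidly decreasing scales. Since they are nearly positive, the total mass does not grow in this process.

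\begin{proof}[Proof of Proposition~\ref{Stability}]
By invariance, we may take~$Q=[0,1)^d$. Suppose the assertion is false. Then for every natural~$n$ there is~$\eps_n>0$ such that, for every~$\delta$, the inequality with~$C_0=n$ fails for some~$\sigma,F,E$. Normalize~$\|\sigma\|=1$. Then
\[
|\sigma|(E)>\frac12,\qquad1-|\sigma(\R^d)|+[\sigma-F]<\frac1{2n},\qquad\|\nabla F\|_1<\frac1{\eps_n}.
\]
For the unit vector~$a_{n,\delta}=\sigma(\R^d)/|\sigma(\R^d)|$, we have
\[
\big\|\sigma-a_{n,\delta}|\sigma|\big\|^2\le\int\Big|\frac{d\sigma}{d|\sigma|}-a_{n,\delta}\Big|^2d|\sigma|=2-2|\sigma(\R^d)|<\frac1n.
\]
Let~$a_n$ be a limit point of~$a_{n,\delta}$ as~$\delta\to0$, and let~$a$ be a limit point of the~$a_n$. We put~$\rho=|\sigma|$ and enlarge~$E$ to an open set. This gives the following property of~$a$.

\begin{quote}
$(*)$ For any~$\eta>0$, there is~$B<\infty$ such that for any~$\delta>0$ one can find a probability measure~$\rho$ and a smooth function~$F$, both supported in~$3Q$, and an open set~$U$ with
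\[
[a\rho-F]<\eta,\quad\|F\|_1+\|\nabla F\|_1\le B,\quad\rho(U)>\tfrac12,\quad\Ha^\beta_\infty(U)<\delta.
\]
\end{quote}
By~\eqref{Mean}, we also have~$|a-\int F|<\eta$ here.

We claim that for any compactly supported probability density~$f$ and any~$\eta>0$, there exist a probability density~$f'$ and an open set~$U'$ such that
\begin{equation}\label{Step}
[a(f'-f)]<5\eta,\qquad\int_{U'}f'>\frac12,\qquad\Ha^\beta_\infty(U')<\eta,
\end{equation}
and~$f'$ is obtained from~$f$ by moving mass by distances at most~$\eta$.

Take~$B$ from~$(*)$. Let~$F^r=r^{-d}F(\cdot/r)$, and let~$\rho^r$ be the similar dilate of~$\rho$. We make three choices in the following order.

First, choose a small~$r$ such that~$\|f*F^r-f\int F\|_1<\eta$ for all~$F$ supported in~$3Q$ with~$\|F\|_1\le B$. This is possible by the continuity of translations of~$f$ in~$L^1$.

Second, take a fine grid and move the mass of~$f$ in each cell to the center of that cell. We get a probability measure~$\lambda$ carried by finitely many points. If the mesh is small enough, then~$\|(\lambda-f)*F^r\|_1<\eta$ for all~$F$ with~$\|\nabla F\|_1\le B$.

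Third, choose~$\delta$ with~$\#(\supp\lambda)\,r^\beta\delta<\eta$, and take~$\rho,F,U$ from~$(*)$.

Put~$\nu=\lambda*\rho^r$ and~$U'=\supp\lambda+rU$. Then~$\nu(U')>1/2$ and~$\Ha^\beta_\infty(U')<\eta$. Moreover,
\[
[a(\nu-f)]\le[\lambda*(a\rho^r-F^r)]+\|(\lambda-f)*F^r\|_1+\Big\|f*F^r-f\int F\Big\|_1+\Big|\int F-a\Big|<4\eta.
\]
Let~$f'=\nu*g$, where~$g$ is a smooth probability density supported in a small ball around the origin. If this ball is small enough, then~$\|f*g-f\|_1<\eta$, and~$\int_{U'}f'>1/2$ because~$U'$ is open. This proves~\eqref{Step}. The total displacement of mass is at most~$\eta$ if~$r$, the mesh, and the ball are small.

Now start from any compactly supported probability density~$f_0$ and apply the claim repeatedly, with parameters~$\eta_n$ such that~$\sum5\eta_n<1/4$. We obtain densities~$f_n$ and open sets~$U_n$. After the~$n$th step, fix a Lipschitz function~$\varphi_n$ with~$0\le\varphi_n\le\mathbf 1_{U_n}$ and~$\int\varphi_nf_n>1/2$. Choose~$\eta_{n+1}$ so small that the strict inequalities~$\int\varphi_mf_n>1/2$, $m\le n$, persist for~$f_{n+1}$.

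The~$f_n$ converge weakly to a compactly supported probability measure~$\nu_\infty$, and~$\nu_\infty(U_n)\ge1/2$ for all~$n$. Hence the set~$E=\bigcap_m\bigcup_{n\ge m}U_n$ satisfies~$\nu_\infty(E)\ge1/2$ and~$\Ha^\beta(E)=0$. In particular,~$E$ is Lebesgue null.

By~\eqref{Step}, there are charges~$e_n$ with~$\|e_n\|<5\eta_n$ and~$a(f_n-f_{n-1})-e_n\in\BV$. Summing and passing to the weak-* limit, we find that
\[
\mu=a(\nu_\infty-f_0)-\sum_ne_n\in\BV.
\]
But~$|\mu|(E)\ge1/2-1/4>0$, which contradicts statement 1).
\end{proof}

\section{Stopping time considerations}\label{S5}

In this section,~$\mu$ is an arbitrary non-zero charge. A dyadic cube is called free for a family~$\Cc$ if it is not contained in any cube of~$\Cc$.

\begin{Le}\label{Stopping}
Let~$\|\mu\|_\beta<\infty$. There exist~$1$-sparse families~$\Rr_n$, $n\in\Z$, each consisting of disjoint cubes, such that
\begin{enumerate}[\textup{(}i\textup{)}]
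\item $\sum_n2^n\Sigma(\Rr_n)\lesssim\|\mu\|_\beta$;
\item $N(Q)\lesssim2^n\ell(Q)^\beta$ if~$Q$ is free for~$\Rr_n$ or belongs to~$\Rr_n$;
\item for any dyadic cube~$D$, the sum of~$\tau(Q)$ over the cubes~$Q\subset D$ that are free for~$\Rr_n$ does not exceed~$2^n\ell(D)^\beta$.
\end{enumerate}
\end{Le}
\begin{proof}
If~$\Sigma(\Cc)<\infty$, let~$\Cc^*$ consist of the maximal dyadic cubes~$D$ with~$\Sigma(\Cc|_D)\ge\ell(D)^\beta$. They are disjoint, each cube of~$\Cc$ lies in one of them, and~$\Sigma(\Cc^*)\le\Sigma(\Cc)$. The family~$\Cc^*$ is~$1$-sparse, because~$\Sigma(\Cc^*|_D)\le\Sigma(\Cc|_D)<\ell(D)^\beta$ for any cube~$D$ that is free for it.

Let~$\mathcal B_n=\{Q\mid N(Q)>2^n\ell(Q)^\beta\}$. Let~$h_n$ be the infimum of~$\Sigma(\Cc)$ over the families~$\Cc$ for which no cube of~$\mathcal B_n$ is free. Fix~$n_0$ and choose successively~$\F_{n_0}\subset\F_{n_0-1}\subset\cdots$, where~$\F_n$ is a maximal~$2$-sparse subfamily of~$\mathcal B_n$. Their union~$\F$ is~$2$-sparse, so
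\[
\sum_{n\le n_0}2^n\Sigma(\F_n)\le2\sum_{Q\in\F}N(Q)\le2\|\mu\|_\beta.
\]
If~$Q\in\mathcal B_n\setminus\F_n$, then, by maximality,~$\Sigma(\F_n|_D)+\ell(Q)^\beta>2\ell(D)^\beta$ for some~$D\supset Q$. Thus no cube of~$\mathcal B_n$ is free for~$\F_n^*$, and~$h_n\le\Sigma(\F_n)$. Since~$n_0$ is arbitrary,~$\sum2^nh_n\le2\|\mu\|_\beta$. Choose a family~$\Cc_n'$ admissible in the definition of~$h_n$ with~$\Sigma(\Cc_n')\le2h_n$ (if~$h_n=0$, then~$\mathcal B_n$ is empty).

Next, consider the minimization problem
\[
y_n=\inf_{\Cc}\Big(2^n\Sigma(\Cc)+\sum_{Q\text{ free for }\Cc}\tau(Q)\Big).
\]
By~\eqref{Telescope},~$0\le y_n\le\|\mu\|$. The infimum is attained. Indeed, along a minimizing sequence the sizes of the cubes are bounded, so the freeness of a given cube depends on finitely many of its ancestors. A diagonal argument and Fatou's lemma then give a minimizer~$\Cc''_n$. Comparing it with~$\Cc_n''\cup\{D\}$, we get (iii) for~$\Cc_n''$. Using it as a competitor for~$y_{n-1}$, we get~$2^{n-1}\Sigma(\Cc_n'')\le y_n-y_{n-1}$. Hence~$\sum2^n\Sigma(\Cc_n'')\le2\|\mu\|$.

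Put~$\Rr_n=(\Cc_n'\cup\Cc_n'')^*$. A cube that is free for~$\Rr_n$ is free for both~$\Cc_n'$ and~$\Cc_n''$. So it only remains to check (ii) for~$Q\in\Rr_n$. The parent~$\hat Q$ of such a cube is free, and~$N(Q)\lesssim N(\hat Q)$.
\end{proof}

From now on, let~$\beta<d$ whenever atoms are concerned. If~$\Omega$ is rational and~$\mu\in\BV$, take~$L$ and~$q$ from the definition of rationality. Multiplying both by~$|\xi|^2$, we may assume that their degree is positive. Otherwise, put~$q=|\xi|^2$ and~$L=q\,\mathrm{Id}$. Let~$\mathcal L_j$ be the differential operator with symbol~$L(2^{-j}\xi)$, and define~$v_j$ by~$\hat v_j(\xi)=\widehat{D_j\mu}(\xi)/q(2^{-j}\xi)$. In both cases,
\[
\mathcal L_jv_j=D_j\mu.
\]
By~\eqref{Factor}, each function~$2^{-j|\alpha|}\partial^\alpha v_j$ has the form~$K_j*u_j$ with a Schwartz kernel~$K$ depending on~$\alpha$. The same is true for~$S_j\mu$. Finally, put~$\chi_{Q,j}=\chi_Q$ if~$j\ge j(Q)$, and~$\chi_{Q,j}=0$ otherwise.

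\begin{St}\label{Piece}
Let~$\beta<d$ and~$\|\mu\|_\beta<\infty$. Let~$\Rr$ be one of the families~$\Rr_n$, $\Rr_{n+1}$, let~$\Rr'$ be a subfamily of the other one, and let~$R\in\Rr_n\cup\Rr_{n+1}$. Define
\begin{equation}\label{Theta}
\theta_j=\chi_{R,j}\prod_{Q\in\Rr}(1-\chi_{Q,j})\prod_{Q\in\Rr'}(1-\chi_{Q,j}),\qquad A^J=\sum_{j<J}\mathcal L_j(\theta_jv_j).
\end{equation}
Then~$\int_D|A^J|\lesssim2^n\ell(D)^\beta$ for all~$J$ and all dyadic cubes~$D$.
\end{St}

By (i), each product has finitely many non-trivial factors. The sum starts at~$j=j(R)$.

\begin{proof}[Proof of Theorem~\ref{Atoms} assuming Proposition~\ref{Piece}]
For the first assertion we may assume~$\|\mu\|_\beta<\infty$. If~$x\in Q$, $j=j(Q)$, and~$2\le4^jt\le8$, then
\[
|e^{t\Delta}\mu(x)|=|e^{(t-4^{-j})\Delta}u_j(x)|\lesssim2^{jd}N(Q).
\]
So, by (ii), the set~$\{\Mx\mu>C2^n\}$ is covered by the cubes of~$\Rr_n$. The first assertion now follows from (i).

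Let us prove a). Let~$\F$ be~$\Lambda$-sparse with~$\Lambda\ge1$, and let~$\omega=\sum_{Q\in\F}\ell(Q)^{\beta-d}\mathbf 1_Q\,dx$. Since~$\beta<d$, any dyadic cube~$D$ satisfies
\[
\omega(D)\le\Lambda\ell(D)^\beta+\ell(D)^d\sum_{Q\supsetneq D}\ell(Q)^{\beta-d}\lesssim\Lambda\ell(D)^\beta.
\]
Thus,~$\omega\lesssim\Lambda\Ha^\beta_\infty$ and
\[
\sum_{Q\in\F}\int_Q|u_{j(Q)}|\le\int\Mx\mu\,d\omega\lesssim\Lambda\int\Mx\mu\,d\Ha^\beta_\infty.
\]
We apply this to the shifts of a~$2$-sparse family and use~\eqref{Tails} with~$M=0$. This gives a).

To prove b), first consider the functions~$A^J$ from~\eqref{Theta}. They are supported in~$3R$ and have zero mean. In the rational case they belong to~$\BV$, because~$L=q\pi$. The pairing of~$\mathcal L_j(\theta_jv_j)$ with a fixed test function is~$O(2^{-j})$ as~$j\to\infty$. Hence the~$A^J$ converge as distributions. By Proposition~\ref{Piece}, they converge weakly-* to a charge of the form~$C2^n\ell(R)^\beta b$, where~$b$ is a~$\beta$-atom. In the rational case,~$b\in\BV$.

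Let~$\Pi_{n,j}=\prod_{Q\in\Rr_n}(1-\chi_{Q,j})$ and fix~$j$. For large~$n$, the family~$\Rr_n$ has no cubes of side at least~$2^{-j}$, so~$\Pi_{n,j}=1$. On the other hand,~$N(Q)>0$ for every~$Q$. By (ii), a given cube of generation~$j$ is not free for~$\Rr_n$ once~$-n$ is large, and then~$\Pi_{n,j}=0$ on it. Therefore,
\[
1=\sum_n(\Pi_{n+1,j}-\Pi_{n,j})=\sum_n\Big(\Pi_{n+1,j}(1-\Pi_{n,j})-\Pi_{n,j}(1-\Pi_{n+1,j})\Big).
\]
Enumerate each family,~$\Rr_n=\{R_1,R_2,\dots\}$, and expand
\[
1-\Pi_{n,j}=\sum_p\chi_{R_p,j}\prod_{h<p}(1-\chi_{R_h,j}),
\]
and similarly for~$1-\Pi_{n+1,j}$. We obtain an identity~$1=\sum_\iota\pm\theta_j^\iota$. Here the index set and the signs do not depend on~$j$, the sum is locally finite for each~$j$, and each~$\theta^\iota$ has the form~\eqref{Theta} with some~$n_\iota$ and~$R_\iota$. Every cube of every family~$\Rr_n$ serves as~$R_\iota$ twice, so by (i),
\[
\sum_\iota2^{n_\iota}\ell(R_\iota)^\beta\lesssim\|\mu\|_\beta.
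\]
Since~$\mathcal L_jv_j=D_j\mu$, for any~$J>0$ we have
\[
S_J\mu-S_{-J}\mu=\sum_\iota\pm(A_\iota^J-A_\iota^{-J}).
\]
The norm of the term with index~$\iota$ is~$O(2^{n_\iota}\ell(R_\iota)^\beta)$ uniformly in~$J$. We pair this identity with a test function and let~$J\to\infty$. The left hand side tends to~$\mu$, and dominated convergence applies on the right. This gives the required decomposition.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Piece}]
In this proof, ``free'' means free for~$\Rr$. Put
\[
s_j=\sum_{\substack{Q\in\Rr_n\cup\Rr_{n+1}\\ j(Q)\le j}}2^{j(Q)-j}\mathbf 1_{3Q}\lesssim1.
\]
The factors in~$\theta_j$ take values in~$[0,1]$, and each cube occurs among them at most three times. By the Leibniz rule, for~$1\le|\alpha|\le\deg L$,
\begin{equation}\label{ThetaBounds}
2^{-j|\alpha|}|\partial^\alpha\theta_j|\lesssim s_j+\dots+s_j^{|\alpha|}\lesssim s_j,\qquad|\theta_j-\theta_{j-1}|\lesssim s_j.
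\end{equation}
If a cube~$Q$ is not free, then~$\theta_j$ vanishes near~$Q$ for all~$j\ge j(Q)$. If~$Q$ is free and~$j(Q)=j$, then on~$Q$ we have~$2^{-j|\alpha|}|\partial^\alpha v_j|\lesssim2^{jd}N(Q)\lesssim2^n2^{j(d-\beta)}$ by (ii). Therefore,
\[
|\mathcal L_j(\theta_jv_j)|\lesssim2^n2^{j(d-\beta)}\quad\text{everywhere.}
\]
Let~$i=j(D)$. Since~$\beta<d$, the terms with~$j<i$ contribute~$O(2^n\ell(D)^\beta)$ to~$\int_D|A^J|$. The other terms vanish on~$D$ unless~$D$ is free. So we assume that~$D$ is free and~$J>i$.

Let~$\mathcal T$ consist of~$D$ and of the cubes of~$\Rr_n\cup\Rr_{n+1}$ that lie in~$5D$ and are smaller than~$D$. For~$j\ge i$, define the~$j$-moderate weight
\[
W_j=\sum_{Q\in\mathcal T,\ j(Q)\le j}2^{j(Q)-j}w_Q.
\]
Clearly,~$W_j\le2W_{j+1}$. Also~$s_j\lesssim W_j$ on~$3D$, since the cubes with~$j(Q)\le i$ contribute~$O(2^{i-j})$ to~$s_j$. By (ii) and the sparseness of~$\Rr_n$ and~$\Rr_{n+1}$,
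\begin{equation}\label{Y}
Y:=\sum_{j\ge i}\int W_j|u_j|\le\sum_{Q\in\mathcal T}N(Q)\lesssim2^n\ell(D)^\beta.
\end{equation}

The difference~$\mathcal L_j(\theta_jv_j)-\theta_jD_j\mu$ consists of terms in which~$\theta_j$ is differentiated. By~\eqref{ThetaBounds} and~\eqref{Moderate}, its norm in~$L^1(D)$ is~$O(\int W_j|u_j|)$. Summation by parts gives
\[
\sum_{j=i}^{J-1}\theta_jD_j\mu=\theta_JS_J\mu-\theta_iS_i\mu-\sum_{j=i+1}^J(\theta_j-\theta_{j-1})S_j\mu.
\]
For the same reasons, all the terms on the right except the first one have total norm~$O(Y)$ in~$L^1(D)$. It remains to estimate~$\int_D\theta_J|S_J\mu|$.

Let~$\Theta_j=\chi_D\theta_j$. For~$j\ge i$, we have~$2^{-j}|\nabla\Theta_j|\lesssim W_j$ and~$|\Theta_{j+1}-\Theta_j|\lesssim W_{j+1}$ everywhere. By~\eqref{Factor} and the second inequality in~\eqref{Moderate},
\[
\int_D\theta_J|S_J\mu|\lesssim\int\Theta_J|u_J|+Y.
\]
The same inequality shows that~$\Theta_{j+1}\le e^{(4^{-j}-4^{-j-1})\Delta}\Theta_j+CW_{j+1}$. Hence
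\[
\int\Theta_{j+1}|u_{j+1}|\le\int\Theta_j|u_j|+\int\Theta_jG_j+C\int W_{j+1}|u_{j+1}|.
\]
We sum over~$i\le j<J$ and note that~$\int\Theta_i|u_i|\lesssim Y$. The function~$\Theta_j$ is at most one and vanishes outside the free cubes of generation~$j$ that lie in~$3D$. Thus, by (iii) and~\eqref{Y},
\[
\int\Theta_J|u_J|\lesssim Y+\sum_{\substack{Q\subset3D\text{ free}\\ j(Q)\ge i}}\tau(Q)\lesssim2^n\ell(D)^\beta.\qedhere
\]
\end{proof}

\end{document}
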